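# The upper bounds in the Arnold–Kozlov–Neishtadt conjectures on the non-torus set

Claude

*Autonomous unpublished manuscript*

**Abstract.** Arnold, Kozlov and Neishtadt conjectured that, in a generic analytic system $h(y)+\varepsilon f(y,x)$, the points lying on no invariant torus have exponentially small measure in two degrees of freedom, and measure of order $\varepsilon$ in more. We prove both upper bounds for prevalent $f$ and all small $\varepsilon$. The perturbation may depend on the actions, $h$ need not be convex, and there is no logarithmic loss. The bound $O(\varepsilon)$ is new even for $\frac12|y|^2+\varepsilon f(x)$.

## 1. Introduction

Let $n\ge2$, let $D\subset\mathbb R^n$ be compact, and let $U\subset\mathbb C^n$ be a bounded neighbourhood of $D$. Let $X$ be the space of bounded holomorphic functions on $U\times\mathbb T^n_s$ that are real at real points, where $\mathbb T^n_s=\{|\operatorname{Im}x_j|<s\}$. Fix $h=h(y)\in X$, put $\omega=\nabla h$, and consider
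$$H=h(y)+\varepsilon f(y,x),\qquad f\in X .$$

A *KAM torus* is an analytic embedded invariant Lagrangian torus on which the flow is analytically conjugate to a Diophantine translation. It need not be a graph over $\mathbb T^n$. The *non-torus set* $\mathcal N=\mathcal N(\varepsilon,f)$ consists of the points of $D\times\mathbb T^n$ that lie on no KAM torus. It is measurable, since the union of the KAM tori is $\sigma$-compact.

If $\det h''\neq0$, classical KAM theory gives $\operatorname{meas}\mathcal N=O(\sqrt\varepsilon)$; see [P1]. This is sharp if only graphs are counted. Arnold, Kozlov and Neishtadt [AKN, Remarks 6.17, 6.18] conjectured that generically $\operatorname{meas}\mathcal N$ is exponentially small if $n=2$ and $\omega\ne0$, and is of order $\varepsilon$ if $n\geq3$.

### Previous results

- For natural systems $\frac12|y|^2+\varepsilon f(x)$ with $n=2$ and generic $f$, Biasco and Chierchia [BC1] sketched a bound $\exp(-c\varepsilon^{-a})$ for some $a<1/6$.
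- For generic natural systems they proved in [BC2] the bound $C\varepsilon|\log\varepsilon|^{11n+4}$. For $n=2$, away from $y=0$, they proved the bound $\exp(-c\varepsilon^{-a})$ with $a<1/24$.
- Barbieri, Biasco, Chierchia and Zaccaria [BBCZ] outlined a bound $\varepsilon|\log\varepsilon|^C$ for convex $h$ and $f=f(x)$. They describe action-dependent $f$ as a much more difficult problem.
- Medvedev, Neishtadt and Treschev [MNT] constructed tori that are not graphs near a single resonance of a general system.

To my knowledge, no bound better than $O(\sqrt\varepsilon)$ was known for general $f(y,x)$.

### New results

We understand "generic" as *prevalent* [HSY], with the following explicit probe. Let $e_\iota$ run over the products of a monomial in $y$ with $\cos k\cdot x$ or $\sin k\cdot x$, multiplied by the weight $e^{-M|\iota|}$. Here $|\iota|$ is the degree of the monomial plus $|k|=\sum|k_j|$, and $M$ is so large that $\|e_\iota\|\le e^{-|\iota|}$. Put
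$$f_\xi=f_0+\sum_\iota\xi_\iota e_\iota ,$$
with the $\xi_\iota$ independent and uniform in $[-1,1]$. A statement holds *for prevalent $f$* if, for **every** $f_0\in X$, it holds for $f_\xi$ almost surely.

**Theorem A.** *Let $n=2$ and $\omega\neq0$ on $D$. Assume that, for some $m\geq2$,*
$$\sum_{j=1}^m|\partial_u^jh(y)|>0\qquad\text{for all }y\in D,\ |u|=1.\tag{H1}$$
*Let $0<a<1/(2m)$; if $m=2$, any $0<a<1/2$ is allowed. Then for prevalent $f$ and all small $\varepsilon>0$,*
$$\operatorname{meas}\mathcal N\le\exp(-\varepsilon^{-a}).$$

Condition (H1) holds for some $m$ unless $h$ is constant on a line segment through a point of $D$. The case $m=2$ is isoenergetic nondegeneracy. The exponent $1/2$ is the one expected from the splitting of separatrices.

For a subspace $\Pi\subset\mathbb R^n$ and a unit vector $u$, put $M_\Pi=\{y:\omega(y)\perp\Pi\}$ and $q_u(y)=h''(y)u\cdot u$. Consider the following condition.

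**(H2)** If $\dim\Pi\in\{1,2\}$ and $u\in\Pi$, then $q_u|_{M_\Pi}$ does not vanish identically near any point of $M_\Pi\cap D$.

**Theorem B.** *Let $n\geq2$ and $\det h''\ne0$ on $D$. For prevalent $f$:*

1. *$\operatorname{meas}\mathcal N=O(\varepsilon^a)$ for every $a<1$.*
2. *If* (H2) *holds, then $\operatorname{meas}\mathcal N=O(\varepsilon)$.*

Condition (H2) holds for convex and quasi-convex $h$. For $n\ge3$ it is open and dense among all $h$ with $\det h''\neq0$, whatever the signature (§5).

**Theorem C.** *Let $n\ge2$, $h=\frac12|y|^2$, and let $D$ be the unit ball. Let $f_0(x)$ have zero mean and Fourier coefficients $O(e^{-|k|s})$. Put*
$$f=f_0+\sum|k|^{-1/2}e^{-|k|s}(\xi_k\cos k\cdot x+\xi_k'\sin k\cdot x),$$
*where the sum has one term for each pair $\pm k\neq0$, and the $\xi_k,\xi'_k$ are independent and uniform in $[-1,1]$. Then almost surely $\operatorname{meas}\mathcal N=O(\varepsilon)$.*

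The constants depend on $f$. We do not prove the conjectured lower bound of order $\varepsilon$. Also, unlike the class in [BC2], our set of perturbations is not shown to contain an open dense set.

### Method

Away from double resonances, $H$ is extremely close to an integrable normal form. The difficulty is to prove that this normal form has twist. In [BC2] this is done by analysing its separatrices. We use two different arguments.

Far from double resonances, polynomials in the first integrals move the twist independently on two tori. Failure of twist on many tori therefore has codimension two, which allows a union bound over all $\varepsilon$ (§3). The use of interpolation polynomials in a product probability space is inspired by Kaloshin and Hunt [KH].

Close to a double resonance, only the dependence of $f$ on the angles survives rescaling. There we move the twist by a potential built from the caustic of the torus (§6). This removes the logarithm.

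## 2. Tools

The letters $C,c$ denote positive constants independent of $\varepsilon$, $\xi$ and the scales introduced below. Exponents written $C_n$ depend only on $n$. We write $\mathcal D(y_0,r,s)=\{|y-y_0|_\infty<r\}\times\mathbb T^n_s$, use sup norms, and denote by $\pi_\Lambda$ the projection onto the Fourier modes in a lattice $\Lambda$.

### Normal form and KAM theorem

The first lemma is Pöschel's [P2]. We recall the proof because we need the dependence on $P$.

**Lemma 1.** *Let $\|P\|\le\eta$ on $\mathcal D(y_0,r,s)$. Suppose that $|\omega\cdot l|\ge\alpha$ there for all $l\notin\Lambda$ with $|l|\le K$, and that $\vartheta=K\eta/(\alpha r)$ is small. Then there is an exact symplectic embedding $\Psi$ of $\mathcal D(y_0,r/2,s/4)$, moving $y$ by $O(\vartheta r)$ and $x$ by $O(\vartheta)$, such that*
$$(h+P)\circ\Psi=N+R,\qquad N=\pi_\Lambda N,$$
$$\|N-h-\pi_\Lambda P\|\le C\vartheta\eta,\qquad\|R\|\le Ce^{-cK}\eta .$$
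*These objects are holomorphic in $P$, and real for real $P$. If $P$ has modes only in a lattice $\Lambda'$, the divisor condition is needed only for $l\in\Lambda'$, and $\Psi$ preserves $\Omega\cdot y$ for all $\Omega\perp\Lambda'$.*

*Proof.* Use the norm $\sum_l\sup|P_l|e^{|l|s'}$, starting from $s'=3s/4$. Let $u_j$ be the part of the current perturbation $P_j$ with modes $l\notin\Lambda$, $|l|\le K$. Solve $\{h,\chi_j\}+u_j=0$, so that $|\chi_j|\le|u_j|/\alpha$. The time-one map of $\chi_j$ gives
$$P_{j+1}=P_j-u_j+\int_0^1\{P_j-(1-t)u_j,\chi_j\}\circ\phi^t_{\chi_j}\,dt .$$
In the first step, shrink the domain by a fixed small fraction. The integral is then $O(\vartheta\eta/K)$.

In each of $\lceil K\rceil$ further steps, shrink by a fraction $c/K$. Inductively $P_j=(P-u_0)+O(\vartheta\eta/K)$, and the first term is holomorphic on the original domain. Cauchy estimates bound the integral by
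$$C(K\eta+K\vartheta\eta)|u_j|/(\alpha r)\le C\vartheta|u_j| .$$
The Lie series converge because $|\chi_j|\le C\vartheta^2r/K^2$. Thus $|u_{j+1}|\le|u_j|/e$, which closes the induction. We finish on a strip of width at least $s/2$, so the modes with $|l|>K$ are $O(e^{-Ks/4}\eta)$ on $\mathbb T^n_{s/4}$. The remaining assertions hold at every step. ∎

The next lemma is a special case of [BC4, Theorem 1], which is restated in the appendix of [BC1].

**Lemma 2.** *There is $C_*=C_*(n)$ with the following property. Let $0<\Delta\le\delta$ be small. Let $E(I)+R(I,\varphi)$ be real-analytic on $\mathcal D(0,\delta,\delta)$, with $|E''|\le1/\Delta$ and $|R|\le\Delta^{C_*}$. Then, apart from a set of measure $\Delta$, the set $\{|I|\le\delta/2:|\det E''|\ge\Delta\}\times\mathbb T^n$ is covered by KAM tori.*

### Charts

Let $g$ range over a Banach space of bounded holomorphic perturbations of $H$. A *$(\delta,\mu)$-chart centred at $z$* is a pair $\Phi_g(I,\varphi)$, $E_g(I)$, holomorphic for $(I,\varphi)\in\mathcal D(0,\delta,\delta)$ and $\|g\|<\delta$, with these properties:

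- For real $g$, $\Phi_g$ is a symplectic embedding of the real domain, and $z\in\Phi_0(\{0\}\times\mathbb T^n)$.
- The periods of $\Phi_g^*(y\cdot dx)-I\cdot d\varphi$ do not depend on $g$.
- $E$ and the first derivatives of $\Phi$ are bounded by $1/\delta$.
- $|(H+g)\circ\Phi_g-E_g|\le\mu$.

Derivatives of any fixed order are bounded by $\delta^{-C}$ on the half-size domain. Since $\Phi_g$ is symplectic, so is $(D\Phi_g)^{-1}$. The inverse function theorem then gives, for $\delta'\le\delta/2$ and real $\|g\|\le\delta'\delta^C$,
$$\Phi_g(\{|I|\le\delta'\}\times\mathbb T^n)\ \text{ contains the ball of radius }\delta'\delta^C\text{ about }z.\tag{1}$$

Write $\langle G\rangle(I)$ for the mean of $G\circ\Phi_0$ over $\varphi$. At $g=0$ we have
$$\partial_gE''[G]=\langle G\rangle''+O(\mu\delta^{-C}\|G\|).\tag{2}$$
Indeed, differentiate $(H+g)\circ\Phi_g=E_g+R_g$ in the direction $G$. By the condition on periods, the field $(D\Phi)^{-1}\partial_g\Phi[G]$ is Hamiltonian, so the derivative of $E(I)$ along it has mean zero. Averaging and Cauchy estimates give (2).

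**Lemma 3.** *Let $N_g=N_g(y,k\cdot x)$ with $k$ primitive, and let $z=(y_1,x_1)$, with $|k|,|y_1|\le1/\delta$. Let $\Gamma$ be the component through $(0,k\cdot x_1)$ of a level set of $(t,\theta)\mapsto N_0(y_1+tk,\theta)$. Suppose that $\Gamma$ is compact, that $|t|\le1/\delta$ on $\Gamma$, and that the gradient has norm at least $\delta$ on $\Gamma$. Suppose that $N_g(y,\theta)$ is holomorphic and bounded by $1/\delta$ within distance $\delta$ of this curve, for $\|g\|<\delta$.*

*Then the family $N_g$ has action-angle variables with the properties of a $(\delta^C,0)$-chart centred at $z$. The first $n-1$ actions are affine functions of $y$, constant along $k$.*

*Proof.* A unimodular matrix with last row $k$ and entries at most $\delta^{-C}$ gives symplectic coordinates $(J,p;x',\theta)$ with $\theta=k\cdot x$. In a ball of radius $\delta^C$ about any point of $\Gamma$, the level set is a single analytic graph. Hence $\Gamma$ has an embedded tubular neighbourhood of width $\delta^C$, and its length lies between $\delta^C$ and $\delta^{-C}$.

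The arclength parametrization of $\Gamma$ extends to $|\operatorname{Im}\sigma|<\delta^C$: solve the unit-speed equation for a short complex time from each real point. Moving along normals, parametrize the nearby curves $N_g=E$ as $(p,\theta)(\sigma;J,E,g)$, holomorphically in a $\delta^C$-neighbourhood.

Let $S=\int_0^\sigma p\,\partial_\sigma\theta\,d\sigma$, and let $2\pi I_n$ be its increment over one turn. On $\Gamma$, the quantity $2\pi|\partial_EI_n|=\oint d\sigma/|\nabla N|$ lies between $\delta^C$ and $\delta^{-C}$. So we can use $I_n$ as a variable in place of $E$. Put
$$\varphi'=x'-p\,\partial_J\theta+\partial_JS,\qquad\varphi_n=-p\,\partial_{I_n}\theta+\partial_{I_n}S .$$
Then $p\,d\theta=dS-(\varphi'-x')\cdot dJ-\varphi_n\,dI_n$, so $(J,I_n;\varphi)$ are symplectic coordinates. Over one turn, $\varphi'$ is unchanged and $\varphi_n$ increases by $2\pi$. On $\Gamma$ we have $|\partial_\sigma\varphi_n|=|\partial_{I_n}E|/|\nabla N|\ge\delta^C$, so the coordinates can be inverted in a $\delta^C$-neighbourhood. Finally subtract from $(J,I_n)$ its value on $\Gamma$ at $g=0$. ∎

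Composing with the map $\Psi$ of Lemma 1 for $\Lambda=\mathbb Zk$ gives a chart for $H$.

### Cells

An *$\ell$-cell* is obtained by confining each $\xi_\iota$ with $|\iota|\le C\log(1/\ell)$ to one interval of a partition of $[-1,1]$ into equal intervals of length comparable to $\ell$. On a cell, $f_\xi$ varies by $O(\ell)$.

**Lemma 4.** *Let $\zeta^1,\dots,\zeta^j$, $j\le2$, be supported on the confined coordinates, with $|\zeta^i|_\infty\le1/\ell$. Let $S$ be a measurable subset of a cell. Suppose that $\{t\in\mathbb R^j:\xi+\sum t_i\zeta^i\in S\}$ has measure at most $v$ for every sequence $\xi$. Then $\mathbb P(S\mid\text{cell})\le v\ell^{-C}$.*

*Proof.* Let $d$ be the number of confined coordinates, fix the other coordinates, and put $\tau=\ell^2/d$. For $t\in[0,\tau]^j$, the translates $S-\sum t_i\zeta^i$ lie in a cube whose volume is at most $(1+C/d)^d\le C$ times that of the cell. Integrating over this cube and over $t$ gives $\tau^j\,\mathbb P(S\mid\text{cell})\le Cv$. ∎

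## 3. Twist for all small $\varepsilon$

In §§3–5, $\varepsilon$ is a small power of $2$ and $H=h+\lambda\varepsilon f_\xi$ with $\lambda\in[\frac12,1]$. Charts allow all perturbations in the complexification of $X$.

Given $0<a<a'$, choose $a=a_0<a_1<\dots<a_7<a'$ and put $\delta_j=\exp(-\varepsilon^{-a_j})$. For every $C$ and all small $\varepsilon$, we have $\delta_{j+1}\le\delta_j^{|\log\varepsilon|^C}$.

Call a point *controlled* for $H$ if it is the centre of a $(\delta_2,\delta_7)$-chart with the following property. For all real $I^1,I^2$ with $|I^i|\le\delta_2/2$ and $|I^1-I^2|\ge\delta_3$, there are real sequences $\zeta^1,\zeta^2$, supported on $|\iota|\le\log(1/\delta_4)$ and bounded by $1/\delta_4$, such that
$$\Big\|\partial_gE''(I^i)\Big[\sum\zeta^j_\iota e_\iota\Big]-\mathbf 1_{i=j}\operatorname{Id}\Big\|\le\tfrac1{100},\qquad i,j\in\{1,2\}.\tag{3}$$

**Proposition 5.** *Let $Y_\varepsilon\subset D\times\mathbb T^n$. Suppose that, for all $\lambda$ and $\xi$, the uncontrolled points of $Y_\varepsilon$ have outer measure at most $m_\varepsilon$. Then almost surely, for all small dyadic $\varepsilon$ and all $\lambda$,*
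$$\operatorname{meas}\big(\mathcal N(\lambda\varepsilon,f_\xi)\cap Y_\varepsilon\big)\le m_\varepsilon+\delta_0 .$$

*Proof.* Divide the $\xi$-space into $\delta_5$-cells, and $[\frac12,1]$ into intervals of length about $\delta_5$. In each product of a cell and an interval, choose a base Hamiltonian. The other Hamiltonians of the product differ from it by some $g$ with $\|g\|\le C\delta_5$. By (1), we can choose $\delta_2^{-C}$ charts satisfying (3) whose half-size images cover the controlled points of the base Hamiltonian, for all these $g$.

Put $\Delta=\delta_6$. Fix a chart and $\lambda$. Let $\Sigma(\xi)$ be the set of real $|I|\le\delta_2/2$ at which $E_g''$ has an eigenvalue of modulus at most $2\Delta$.

Fix $I^1,I^2$ at distance at least $\delta_3$, and move $\xi$ within the cell by $(t_1\zeta^1+t_2\zeta^2)/(\lambda\varepsilon)$. Since $\delta_2^{-C}\delta_5/\delta_4\to0$, estimate (3) holds throughout the cell with $1/50$ on the right. By Weyl's inequality, each ordered eigenvalue of $E_g''(I^i)$ equals $t_i$ plus a $\frac1{10}$-Lipschitz function of $t$. For each choice of one eigenvalue at each point, the set of $t$ where both have modulus at most $2\Delta$ therefore has diameter $O(\Delta)$. Lemma 4 gives
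$$\mathbb P(I^1,I^2\in\Sigma\mid\text{cell})\le\Delta^2\delta_5^{-C}.$$
If $\operatorname{meas}\Sigma\ge\delta_3$, then the pairs in $\Sigma^2$ at distance at least $\delta_3$ have measure at least $\delta_3^2/2$, because $n\geq2$. By Fubini's theorem and Markov's inequality,
$$\mathbb P(\operatorname{meas}\Sigma\ge\delta_3\mid\text{cell})\le\Delta^2\delta_5^{-C}.$$

Take a union bound over the charts and over a grid of values of $\lambda$ of mesh $\Delta\delta_5$. The total conditional probability is at most $\Delta\delta_5^{-C}\le\varepsilon$, in every cell. By Borel–Cantelli, almost surely none of these events occurs for small dyadic $\varepsilon$.

The matrix $E_g''$ is $\delta_2^{-C}$-Lipschitz in $\lambda$. Hence, for every $\lambda$ and every chart, $|\det E_g''|\ge\Delta^n$ outside a set of actions of measure $\delta_3$. Lemma 2 applies because $\delta_7\le\Delta^{nC_*}$. The charts together contain non-torus measure at most $\delta_2^{-C}\delta_3\le\delta_0$. ∎

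We next show that most points are controlled. Suppose that Lemma 1 applies to $H+g$, for $\|g\|\le\delta_1$, with $\Lambda=\mathbb Zk$, $k$ primitive, and
$$|k|\le K,\qquad\varepsilon^{-a'}\le K\le\varepsilon^{-1},\qquad r\ge\varepsilon^2,\qquad \varepsilon^{10}\le\eta\le1.$$
Let $u$ be the unit vector along $k$. Fix $C_\star$ with $C_\star\eta\ge2\|N-h\|+\eta$. Call $y$ *confined* if each of the two segments from $y$ to $y\pm ru/20$ contains a point where $|h-h(y)|\ge C_\star\eta$.

**Lemma 6.** *The uncontrolled points of $\{|y-y_0|<r/200\}\times\mathbb T^n$ have outer measure at most*
$$\delta_0^2+(2\pi)^n\operatorname{meas}\{|y-y_0|<r/100:\ y\text{ is not confined}\}.$$

*Proof.* Since $\Psi$ preserves volume and moves $y$ by $O(\vartheta r)$, we may count points in normal form coordinates, over the ball $|y-y_0|<r/100$.

*Existence of charts.* Fix a line parallel to $u$ that contains a confined point of this ball. Let $y_1$ be its point nearest to $y_0$, and put $F(t,\theta)=N(y_1+rtu,\theta)$. This function is holomorphic and bounded on a fixed neighbourhood of $[-\frac1{10},\frac1{10}]\times\mathbb T$. Its level curves through confined points stay in the interior of this cylinder.

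On every segment $\theta=\theta_0$ or $\theta=\theta_0+t$ crossing the cylinder, $F$ oscillates by at least $\eta$. Put $\nu=|\log\varepsilon|$. By Jensen's formula, a level set meets each such segment at most $C\nu$ times. Integrating over $\theta_0$ shows that it has length at most $C\nu$. Cartan's lemma, applied to $\partial_tF(\cdot,\theta)$, gives
$$\operatorname{area}\{|\nabla F|\le\gamma\}\le C\gamma^{c/\nu}.$$

Along the Hamiltonian flow of $F$, the function $\log|\nabla F|$ has bounded derivative. So a closed orbit that meets $\{|\nabla F|\le\gamma\}$ either lies in $\{|\nabla F|\le2\gamma\}$ or spends time at least $c$ there. It spends time at most $C\nu/\gamma'$ in $\{|\nabla F|\ge\gamma'\}$. The area element is $dF\,d(\text{time})$. Hence, for $\gamma'\ge2\gamma$, these orbits fill an area at most
$$C\nu\gamma^{c/\nu}/\gamma'+C(\gamma')^{c/\nu}.$$
Take $\gamma=\delta_1$ and $\gamma'=\gamma^{c/2\nu}$. The area is then $o(\delta_0^2)$, uniformly in the line. By Lemma 3, every other confined point is the centre of a $(\delta_1^C,\delta_7)$-chart. We restrict this chart to size $\delta_2$.

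*Control.* Let $\mathbf F=(J,N)$, where $J$ denotes the first $n-1$ actions. In the chart, $\mathbf F$ is a diffeomorphic function of $I$, with derivative and inverse derivative bounded by $\delta_1^{-C}$. Hermite interpolation at $\mathbf F(I^1)$ and $\mathbf F(I^2)$ gives polynomials $P^1,P^2$ of bounded degree, with coefficients at most $\delta_3^{-C}$, such that
$$(P^j\circ\mathbf F)''(I^i)=\mathbf 1_{i=j}\operatorname{Id}.$$

The functions $P^j\circ\mathbf F\circ\Psi^{-1}$ are holomorphic and bounded by $\delta_3^{-C}$ on all of $\mathcal D(y_0,r/3,s/5)$. The image of the chart lies in $\mathcal D(y_0,r/4,s/8)$. Truncating their Taylor–Fourier series at degree $C\log(1/\delta_3)$ therefore makes an error at most $\delta_3$ on that image. In the basis $e_\iota$, the truncations have coefficients at most
$$\delta_3^{-C}(C/r)^{C\log(1/\delta_3)}\le\delta_3^{-C\nu}\le1/\delta_4 .$$
Now (2) and Cauchy estimates give (3). ∎

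## 4. Proof of Theorem A

Choose $a'>a$ in the permitted range and put $K=\varepsilon^{-a'}$. For independent $k,l\in\mathbb Z^2$, Cramer's rule gives
$$c\le|\omega\cdot k||l|+|\omega\cdot l||k|.\tag{4}$$
By (H1) and Taylor's formula, $h$ oscillates by at least $cr^m$ on every short segment of length $r$ near $D$. We show that the uncontrolled points have measure at most $\varepsilon^{-C}\delta_0^2$. Proposition 5 then gives the bound $2\delta_0$. This proves the theorem, since $a$ ranges over an open interval.

**General $m$.** By (4), the vectors $l$ with $|l|\le K$ and $|\omega(y_0)\cdot l|\le c/K$ lie in one lattice $\mathbb Zk$. If there are none, choose $k=(1,0)$. Lemma 1 applies with $\alpha=c/K$, $r=c/K^2$ and $\eta=C\varepsilon$, because $K^4\varepsilon\to0$. All points are confined, because $r^m\gg\varepsilon$. Apply Lemma 6 on $\varepsilon^{-C}$ balls covering $D$.

**The case $m=2$.** Choose $a'<b<1/2$ and put $K_1=|\log\varepsilon|^2$.

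Suppose first that $|\omega(y_0)\cdot k|\le\varepsilon^b$ for a primitive $k$ with $|k|\le K_1$. Take $r=\varepsilon^b$. By (4), Lemma 1 applies with $\alpha=c/K_1$ and $\vartheta=O(K_1\varepsilon^{1-a'-b})$. All points are confined because $r^2\gg\varepsilon$, and we apply Lemma 6.

Otherwise, first apply Lemma 1 with $\Lambda=\{0\}$, cutoff $K_1$, $\alpha=\varepsilon^b/2$ and radius $r_1=c\varepsilon^b/K_1$. For $\|g\|\le\delta_1$ this gives
$$(H+g)\circ\Psi_{1,g}=h_1(y)+O(\varepsilon^{10}),$$
where $h_1$ is the normal form at $g=0$. Since $\varepsilon/r_1^2\to0$, the function $h_1$ is $C^2$-close to $h$ on a smaller polydisc. It therefore satisfies (4), and (H1) with $m=2$, uniformly. Its third derivatives are $O(\varepsilon^{-1/2})$.

On polydiscs of radius $r=\varepsilon^2$, apply Lemma 1 again, to $h_1$, with cutoff $K$, $\alpha=c/K$ and $\eta=C\varepsilon^{10}$. All points are confined because $r^2\gg\eta$. The proof of Lemma 6 gives charts and test polynomials in the intermediate coordinates.

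Compose the charts with $\Psi_{1,g}$ and the polynomials with $\Psi_{1,0}^{-1}$. The resulting functions are bounded by $\delta_3^{-C\nu}$ on $\mathcal D(y_0,r_1/3,s/5)$. Truncate them once more, at degree $C\nu\log(1/\delta_3)$. The coefficients are at most $\delta_3^{-C\nu^2}\le1/\delta_4$, so (3) holds in the original coordinates. ∎

## 5. Away from double resonances

Assume now that $\det h''\ne0$. After splitting $D$ into finitely many pieces, we may assume that $\omega$ is a diffeomorphism near $D$.

In frequency coordinates, $M_\Pi$ is an open piece of $\Pi^\perp$. Under (H2), compactness shows that at every point some derivative of $q_u$ along $M_\Pi$, of bounded order, is at least $c$ in modulus. This holds uniformly in $\Pi$ and $u$ on a neighbourhood $D'$ of $D$. The one-dimensional sublevel estimate and Fubini's theorem give $c_0\in(0,1]$ with
$$\operatorname{vol}\{y\in M_\Pi\cap D':|q_u(y)|\le t\}\le Ct^{c_0}.\tag{5}$$
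If $M_\Pi$ has dimension zero, volume means counting measure.

The same compactness argument shows that (H2) is open. To see that it is dense for $n\ge3$, suppose it fails at $y$, and take a unit vector $w\perp\Pi$. Then $q_u$ vanishes along the curve $\omega^{-1}(\omega(y)+tw)$. Its $j$-th derivative along this curve is $D^{j+2}h[u,u,v,\dots,v]$ plus terms in lower derivatives of $h$, where $v=(h'')^{-1}w\ne0$. The conditions for $0\le j\le3n$ are thus independent conditions on the jet of $h$. Since $(y,u,w)$ has only $3n-2$ parameters, transversality shows that adding almost any small polynomial of degree $3n+2$ to $h$ restores (H2).

Put $b=c_0/4$, and fix $\beta>0$ small in terms of $n$ and $c_0$. For dyadic $\rho$, write $K=\rho^\beta$ and define
$$D_\rho=\{y\in D:\ |\omega\cdot k|,|\omega\cdot l|\le\rho\sqrt\varepsilon\ \text{ for some independent }k,l\text{ with }|k|,|l|\le K\}.$$
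These sets increase with $\rho$, and
$$\operatorname{meas}D_\rho\le CK^{C_n}\rho^2\varepsilon.\tag{6}$$

**Proposition 7.** *Assume* (H2). *Let $\sigma>0$ be small, and let $\rho_1$ be dyadic and comparable to $\varepsilon^{-\sigma/2}$. Almost surely, for all small dyadic $\varepsilon$ and all $\lambda$, the part of $\mathcal N(\lambda\varepsilon,f_\xi)$ over $D\setminus D_{\rho_1}$ has measure at most $\varepsilon^{1+c}$.*

*Proof.* Let $\rho_2$ be dyadic and comparable to $\varepsilon^{b-1/2}$. Split $D\setminus D_{\rho_1}$ into the shells $D_{2\rho}\setminus D_\rho$, for $\rho_1\le\rho<\rho_2$, and the last shell $D\setminus D_{\rho_2}$, for which we put $\rho=\rho_2$.

About a point of a shell, Lemma 1 applies modulo some $\mathbb Zk$, with
$$r=c\rho\sqrt\varepsilon/K,\qquad\alpha=\rho\sqrt\varepsilon/2,\qquad\eta=C\varepsilon,\qquad\vartheta=O(K^2/\rho^2).$$
Cover each shell by balls of radius $r/200$ with bounded overlap, and take $a'<\sigma\beta/2$. By Lemma 6 and Proposition 5, it suffices to estimate the unconfined points.

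At such a point, $h$ oscillates by $O(\varepsilon)$ on a segment of length $r/20$. Since $r\le\varepsilon^b$, the function $h$ is within $O(\varepsilon)$ of its Taylor polynomial of degree $\lceil1/b\rceil$ there. Equivalence of norms on such polynomials gives
$$|\omega\cdot u|\le C\varepsilon/r,\qquad|q_u|\le C\varepsilon/r^2.\tag{7}$$

In a shell other than the last, we also have $|\omega\cdot l|\le C\rho\sqrt\varepsilon$ for some $l$ independent of $k$ with $|l|\le2K$. So the projection of $\omega$ to $\Pi=\operatorname{span}(k,l)$ lies in a parallelogram of area $O(K^2\varepsilon)$, within distance $O(K\rho\sqrt\varepsilon)$ of $0$. Use (5) and sum over $k$ and $l$. The unconfined measure is at most
$$CK^{C_n}\varepsilon\,(\rho^{-2}+\varepsilon^b)^{c_0}.\tag{8}$$
In the last shell, use (7) and (5) with $\Pi=\mathbb Rk$. This gives
$$CK^{C_n}\varepsilon^{1-b}\,\varepsilon^{(1-2b)c_0}.\tag{9}$$
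For $\beta$ small, independently of $\sigma$, both bounds are $O(\varepsilon^{1+c})$. There are $O(|\log\varepsilon|)$ shells. ∎

## 6. Near double resonances

In this section $\varepsilon$ need not be dyadic, and $H=h+\varepsilon f_\xi$.

**Proposition 8.** *Assume* (H2). *There are $\sigma,c,\rho_0>0$ and random variables $B_\rho\geq0$, independent of $\varepsilon$, such that $\mathbb EB_\rho\le C\rho^{-c}$ and*
$$\operatorname{meas}\big(\mathcal N\cap((D_{2\rho}\setminus D_\rho)\times\mathbb T^n)\big)\le\varepsilon B_\rho\qquad\text{for dyadic }\rho_0\le\rho\le\varepsilon^{-\sigma}.$$

We first study the rescaled model that appears in the heuristic argument of [AKN].

### The model

Let $\Lambda=\Pi\cap\mathbb Z^n$, where the plane $\Pi$ is spanned by two integer vectors of length at most $2K$. Consider
$$\mathcal H=Q(p)+V(x),\qquad Q=\tfrac12Ap\cdot p,$$
on $\mathcal D(0,\rho^2,s/4)$. Assume that $|A|,|A^{-1}|,\|V\|\le C$, and that $V$ has modes in $\Lambda$. Charts now allow all bounded holomorphic perturbations with modes in $\Lambda$.

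Let $\mathcal P$ be the set of real $|p|\le C\rho K$ for which no two independent $l\in\Lambda$ satisfy $|l|\le K$ and $|Ap\cdot l|\le\rho/2$. Call $A$ *flat* if $|Au\cdot u|\le\rho^{2b-2}$ for a unit vector $u$ parallel to some $k\in\Lambda$ with $0<|k|\le2K$.

**Lemma 9.** *Let $\rho$ be large. Outside a set of measure*
$$C\rho^{n-2}K^{C_n}\big(\rho^{-1/3}+\rho^b\,\mathbf 1_{A\text{ flat}}\big),\tag{10}$$
*every point of $\mathcal P\times\mathbb T^n$ is the centre of a $(\rho^{-C},Ce^{-cK})$-chart for $\mathcal H$. In this chart $\Omega\cdot p$ is affine in $I$ for every $\Omega\perp\Lambda$, and one of the following holds.*

- *(a) $|\det E''(0)|\ge\rho^{-C}$.*
- *(b) $\partial_g\det E''(0)[G]=1$ for a real trigonometric polynomial $G(x)$ with modes in $\Lambda$, degree at most $C\log\rho$, and coefficients at most $\rho^C$.*

*Proof.* **Step 1: coordinates.** Put $r=c\rho/K$, and cover $\mathcal P$ by $CK^{C_n}$ balls of radius $r/20$ centred in $\mathcal P$. Around each ball, Lemma 1 applies with $\alpha=\rho/4$, modulo $\mathbb Zk$ for some primitive $k\in\Lambda$ with $|k|\le2K$. Put $\kappa=K^2/\rho^2$. We obtain
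$$N=Q(p)+V_k(\theta)+W,\qquad\theta=k\cdot x,\qquad W=O(\kappa),$$
where $V_k(k\cdot x)=\pi_{\mathbb Zk}V$. The map $\Psi$ moves the angles by $O(\kappa)$. It preserves $\Omega\cdot p$ for $\Omega\perp\Lambda$, so this function is affine in the actions of Lemma 3.

Let $u$ be the unit vector along $k$, and put $L=\min(|Au\cdot u|^{-1/2},\rho^{1-b})$. Choose an orthonormal basis $u,v_1,\dots,v_{n-1}$ with $Au\in\operatorname{span}(u,v_1)$. Write
$$p=Ltu+L^{-1}J_1v_1+\sum_{i\ge2}J_iv_i .$$
This change preserves volume. In the variables $(J,t)$, the Hessian of $Q$ is bounded and has determinant $\det A$, so its inverse is bounded too. Since $L\ll r$, Cauchy estimates are available on $(J,t)$-balls of any fixed radius.

The actions of Lemma 3 are affine functions of $J$ and $\mathcal A=\oint t\,d\theta$. The matrix of this relation and its inverse are bounded by $\rho^C$.

**Step 2: points with $|\partial_tQ|\ge C_0$.** Work on a complex ball of large fixed radius $R_0$ about the point, with $C_0\gg R_0$. Solving $N(J,t,\theta)=Q(J,t')$ gives $t=t'+O(1/|\partial_tQ|)$. The mean $\bar t=\mathcal A/2\pi$ satisfies the same estimate. So the energy equals $Q(J,\bar t)+O(1)$, with a constant independent of $R_0$. Its Hessian is $Q''+O(R_0^{-2})$. Thus Lemma 3 gives a chart satisfying (a).

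**Step 3: the discarded set.** The remaining region $|\partial_tQ|\le C_0$ has volume at most $C(\rho K)^{n-1}/L$. If $L=\rho^{1-b}$, then $A$ is flat and we discard this region. This gives the second term of (10).

Otherwise $\partial_t^2Q=\pm1$. Change the sign of $\mathcal H$ if necessary, and complete the square by a bounded shear of $t$. Then
$$N=Q_0(J)+F,\qquad F=\tfrac12t^2+V_k(\theta)+W(J,t,\theta),$$
where $Q_0''$ and its inverse are bounded. The orbits under consideration stay in $|t|\le C$.

Let $\nabla$ be the gradient in $(t,\theta)$, let $\langle\cdot\rangle$ denote the time average on an orbit of $F$, and put $\gamma=\kappa^{4/3}$. For a small constant $c_2$, keep only the orbits on which
$$\min|\nabla F|>\gamma,\qquad\langle|\nabla F|^{-2}\rangle\le c_2\kappa^{-2}.\tag{11}$$
We claim that, for each $J$, this discards an area $O(\kappa^{2/3})$.

Let $F_*(\theta)=\min_tF$. At a point where $|\nabla F|\le\gamma$, we have $|F_*'|\le C\gamma$ and $|F-F_*|\le C\gamma^2$. Divide the $\theta$-circle into intervals of length about $\gamma$. The values of $F$ at such points over one interval lie in an interval of length $O(\gamma^2)$. So all these values form a set of measure $O(\gamma)$. Since $F_{tt}\ge1/2$, the preimage of this set has area $O(\sqrt\gamma)$. Moreover,
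$$\iint_{|\nabla F|>\gamma}\frac{dt\,d\theta}{|\nabla F|^2}\le\iint\frac{2\,dt\,d\theta}{F_t^2+\gamma^2}\le\frac C\gamma .$$
By Markov's inequality, the second condition of (11) discards a further area $O(\kappa^2/\gamma)$. This proves the claim.

The relevant $J$ have measure $O((\rho K)^{n-1})$, so we obtain the first term of (10). Lemma 3 gives a chart at each remaining point. Fix one of them.

**Step 4: at most one eigenvalue is small.** Let $e$ be the value of $F$ on the orbit and $T$ its period, so that $\rho^{-C}\le T\le\rho^C$. In the variables $(J,\mathcal A)$, the gradient of the energy is
$$\big(\nabla Q_0(J)+\langle W_J\rangle,\ 1/T\big).\tag{12}$$
Let a dot denote $d/d\tau$ along a line $I=\tau v$ with $|v|=1$. The linear map $v\mapsto(\dot J,\dot e)$ and its inverse are bounded by $\rho^C$. The divergence theorem gives, for integrals with respect to time along the orbit,
$$\frac d{d\tau}\oint G=\oint\Big[G_J\cdot\dot J+\operatorname{div}\Big(G\,(\dot e-W_J\cdot\dot J)\frac{\nabla F}{|\nabla F|^2}\Big)\Big].$$

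Suppose that $|\dot e|\le C_2\kappa|\dot J|$. The large constant $C_2$ will be fixed in Steps 5 and 6, independently of $c_2$. Applying the formula to $G=1$ and $G=W_J$ gives
$$\Big|\frac d{d\tau}\langle W_J\rangle\Big|\le C\big(\kappa+C_2\kappa^2\langle|\nabla F|^{-2}\rangle\big)|\dot J| .$$
If $c_2$ is small, (11) makes this less than $|Q_0''\dot J|/2$. By (12), $|E''v|\ge\rho^{-C}$.

This applies in particular on the hyperplane $\dot e=0$. So $n-1$ eigenvalues of $E''(0)$ have modulus at least $\rho^{-C}$.

Now let $v$ be a unit eigenvector for the eigenvalue of least modulus. If this modulus is at least $\rho^{-C'}$, then (a) holds. Here $C'$ will be chosen last. We may therefore assume that the modulus is smaller. Then
$$|\dot e|>C_2\kappa|\dot J|,\qquad|\dot e|\ge\rho^{-C}.\tag{13}$$

**Step 5: projection to the original angles.** Use as coordinates the normal form momenta $(J,t)$ together with the *original* angles $x$. The original angles differ from the normal form angles by $O(\kappa)$. So, on a fixed complex domain, $F=\frac12t^2+V_k(k\cdot x)+O(\kappa)$ and the Liouville density is $1+O(\kappa)$.

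The Morse lemma in $t$ gives a coordinate $w=t+O(\kappa)$ with
$$F=\tfrac12w^2+Y(J,x),\qquad Y=V_k(k\cdot x)+O(\kappa).$$
The Liouville density becomes a holomorphic function $\mathfrak m(J,w,x)=1+O(\kappa)$.

Put $Z(\tau,x)=e(\tau)-Y(J(\tau),x)$. The torus $I=\tau v$ is a component of $\{J=J(\tau),\ w^2=2Z\}$. Since $Y_J=O(\kappa)$, (13) gives, for large $C_2$,
$$\tfrac12\le\dot Z/\dot e\le2\qquad\text{at all real }x.\tag{14}$$

**Step 6: the torus has a caustic.** Suppose that $w\ne0$ everywhere on the torus. Then the torus is a graph over $\mathbb T^n$. Computing the volume between neighbouring tori gives
$$(2\pi)^{n-1}T=\int_{\mathbb T^n}\mathfrak m(J,\pm\sqrt{2Z},x)\,(2Z)^{-1/2}\,dx .$$
The $\tau$-derivative of the integrand is
$$-\mathfrak m\dot Z(2Z)^{-3/2}+\mathfrak m_J\cdot\dot J\,(2Z)^{-1/2}\pm\mathfrak m_w\dot Z(2Z)^{-1}.$$
Here $Z\le C$ and $\mathfrak m_J,\mathfrak m_w=O(\kappa)$. By (13) and (14), the first term has constant sign and dominates when $C_2$ is large. Hence $|\dot T|\ge c|\dot e|T$. By (12), $|E''v|\ge\rho^{-C}$, which is a contradiction for large $C'$. So $w$ vanishes somewhere on the torus.

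**Step 7: a potential that moves the twist.** The torus is therefore symmetric under $w\mapsto-w$, and it projects onto a component $\mathcal O_\tau$ of $\{Z\ge0\}$. It is a regular level of the first integrals, so $d_xZ\neq0$ on $\partial\mathcal O_\tau$. For any potential $G(x)$,
$$\langle G\rangle(\tau v)=\int_{\mathcal O_\tau}G\,\psi\,Z^{-1/2}dx,\qquad\psi=\frac{\mathfrak m(J,\sqrt{2Z},x)+\mathfrak m(J,-\sqrt{2Z},x)}{\sqrt2\,(2\pi)^{n-1}T}.$$
The numerator is even in $\sqrt Z$. So $\psi$ is holomorphic for $|\tau|<\rho^{-C}$ and $x$ in a *fixed* strip. Its modulus lies between $\rho^{-C}$ and $\rho^C$, and it is positive on $\mathcal O_\tau$.

At $\tau=0$, put
$$P=\tfrac34\psi\dot Z^2-Z\big(\dot\psi\dot Z+\tfrac12\psi\ddot Z\big)+Z^2\ddot\psi,\qquad G=Z^2P .$$
Since $d_xZ\ne0$ on the boundary, we have $\partial_\tau^2(\psi Z_+^{-1/2})=PZ_+^{-5/2}$ as distributions near $\mathcal O_0$. Also $Z^2Z_+^{-5/2}=Z_+^{-1/2}$. Therefore
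$$\langle G\rangle''(0)\,v\cdot v=\int_{\mathcal O_0}P^2Z^{-1/2}dx=\langle P^2/\psi\rangle(0).$$
At a point with $w=0$ we have $Z=0$, so $P\ge\rho^{-C}$ by (13) and (14). In the chart, $P$ is $\rho^C$-Lipschitz in $\varphi$. Hence the last average is at least $\rho^{-C}$.

The function $G$ is bounded by $\rho^C$ on a fixed strip. It has modes in $\Lambda$, because the whole construction commutes with translations of $x$ by $\Pi^\perp$. Truncating $G$ at degree $C\log\rho$ preserves the lower bound. By (2), $\partial_gE''[G]v\cdot v\ge\rho^{-C}$.

Finally, diagonalize $E''(0)$. The derivative $\partial_g\det E''[G]$ equals $\partial_gE''[G]v\cdot v$ times the product of the other $n-1$ eigenvalues, up to an error $O(\rho^{C-C'})$. None of the constants $C$ depends on $C'$. For large $C'$ the derivative therefore has modulus at least $\rho^{-C}$. Rescaling $G$ gives (b). ∎

### Proof of Proposition 8

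**Reduction to the model.** Each $y\in D_{2\rho}\setminus D_\rho$ lies within $C\rho K\sqrt\varepsilon$ of $M_\Pi$, for one of $CK^{2n}$ planes $\Pi$ as above. Fix $\Pi$ and $\Lambda$.

Discard those $y$ with $|\omega(y)\cdot l|\le\varepsilon^{1/4}$ for some $l\notin\Lambda$, $|l|\le|\log\varepsilon|^2$. Since $\operatorname{dist}(l,\Pi)\ge c/K^2$, the measure discarded for all planes together is at most $\rho^C|\log\varepsilon|^{2n}\varepsilon^{5/4}$. For small $\sigma$ this is $O(\varepsilon/\rho)$. Let $S_\Pi$ be the remaining set.

Let $y_0\in M_\Pi$ be within $C\rho K\sqrt\varepsilon$ of $S_\Pi$. Apply Lemma 1 modulo $\Lambda$, with cutoff $|\log\varepsilon|^2$, $r=\varepsilon^{1/3}$ and $\alpha=\varepsilon^{1/4}/2$. Put $y=y_0+\sqrt\varepsilon\,p$. For small $\sigma$, we get on $\mathcal D(0,\rho^2,s/4)$
$$\frac{H\circ\Psi-h(y_0)}\varepsilon=\Omega\cdot p+\mathcal H_{y_0,\xi}+O(\varepsilon^{1/5}),\tag{15}$$
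where
$$\Omega=\frac{\omega(y_0)}{\sqrt\varepsilon}\perp\Lambda,\qquad\mathcal H_{y_0,\xi}=\tfrac12h''(y_0)p\cdot p+\pi_\Lambda f_\xi(y_0,x).$$
The map $\Psi$ moves $p$ by $O(\varepsilon^{1/5})$. The model $\mathcal H_{y_0,\xi}$ does not depend on $\varepsilon$.

**Twist of the model.** Divide $M_\Pi\cap D'$ into pieces of diameter at most $\ell$, and the $\xi$-space into $\ell$-cells. In each product of a piece and a cell, choose a base model and apply Lemma 9 to it.

Shrink its charts to $|I|\le\delta'=\rho^{-C}$, so that (a) or (b) persists up to a factor $2$ for these $I$ and for $\|g\|\le\delta'$. By (1), $\rho^C$ of the shrunken charts cover the non-exceptional points, for all $\|g\|\le\rho^{-C}$. These constants are uniform in the base model. So we may choose $\ell=\rho^{-C}$ small enough that this applies to $g=\mathcal H_{y_0,\xi}-\mathcal H_{\rm base}$ throughout the product.

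Fix $y_0$, a chart and $I$. In case (a), $|\det E_g''(I)|\ge\rho^{-C}$. In case (b), write $G=\sum\zeta_\iota e_\iota$, using only those $e_\iota$ that do not depend on $y$. Then $|\zeta|_\infty\le\rho^C$. Within the cell, $\det E_g''(I)$ has derivative at least $1/2$ along $\zeta$. In either case, Lemma 4 gives
$$\mathbb P\big(|\det E_g''(I)|<\Delta\mid\text{cell}\big)\le\Delta\rho^C .$$

Define $B_\Pi(y_0,\xi)$ as the bound (10) for the base model, plus
$$\sum_{\rm charts}\Big(\Delta+(2\pi)^n\operatorname{meas}\{|I|\le\delta':|\det E_g''(I)|<\Delta\}\Big).$$
This function is measurable and independent of $\varepsilon$. Choose $\Delta=\rho^{-C}$ so small that the sum has expectation at most $1/\rho$. By (5), the pieces that have a flat base model have total volume at most $CK^n\rho^{-c_0}$. Hence
$$\mathbb E\int_{M_\Pi\cap D'}B_\Pi\,dy_0\le C\rho^{n-2}K^{C_n}\big(\rho^{-1/3}+\rho^{b-c_0}\big).\tag{16}$$

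**Return to $H$.** In each chart, the Hamiltonian (15) is $E_g(I)$, plus an affine function of $I$, plus an error $O(e^{-cK}+\varepsilon^{1/5})$. Choose $\rho_0$ large and $\sigma$ small, so that this error is at most $\Delta^{C_*}$. Then Lemma 2 applies.

Points over $S_\Pi$ with $|y-y_0|\le C\rho K\sqrt\varepsilon$ correspond to points over the set $\mathcal P$ of the base model, because $y\notin D_\rho$. So the non-torus points among them have measure at most $\varepsilon^{n/2}B_\Pi(y_0,\xi)$.

Integrate over $y_0$. Each $y\in S_\Pi$ is counted for a set of $y_0$ of volume at least $c(\rho\sqrt\varepsilon)^{n-2}$. The required inequality therefore holds with
$$B_\rho=\frac C\rho+C\rho^{2-n}\sum_\Pi\int_{M_\Pi\cap D'}B_\Pi\,dy_0 .$$
Since $K=\rho^\beta$ with $\beta$ small, (16) gives $\mathbb EB_\rho\le C\rho^{-c}$. ∎

## 7. Proofs of Theorems B and C

**Theorem B(2).** By Proposition 8, the sum $\sum_\rho\rho^{c/2}B_\rho$ over dyadic $\rho\geq\rho_0$ has finite expectation. It is therefore finite almost surely. Use Proposition 7 with the same $\sigma$. The two propositions together cover $D\setminus D_{\rho_0}$, because rounding $\varepsilon$ to a dyadic number amounts to changing $\rho$ by at most a factor $2$.

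Thus almost surely, for all small $\varepsilon$ and all dyadic $\rho\ge\rho_0$,
$$\operatorname{meas}\big(\mathcal N\setminus(D_\rho\times\mathbb T^n)\big)\le C_f\,\varepsilon\,(\rho^{-c}+\varepsilon^c).\tag{17}$$
Taking $\rho=\rho_0$ and using (6) gives $\operatorname{meas}\mathcal N=O(\varepsilon)$. ∎

Estimate (17) also locates the non-torus set as predicted in [AKN]. Up to an arbitrarily small multiple of $\varepsilon$ in measure, it lies within $O(\sqrt\varepsilon)$ of finitely many double resonances.

**Theorem B(1).** Repeat the proof of Proposition 7 without using (5), and with $b,\beta,\sigma$ arbitrarily small. The bounds (8) and (9) hold with $c_0=0$. Together with (6) for $\rho=\rho_1$, they give $\operatorname{meas}\mathcal N=O(\varepsilon^{1-C_n(b+\beta+\sigma)})$ almost surely. Let $b,\beta,\sigma$ tend to $0$ along a sequence. ∎

**Theorem C.** The proof of Proposition 8 moves only the coefficients of functions of $x$. It needs only that their weights are at least $e^{-C|k|}$, and that the terms of the random series decay exponentially on some strip. So it applies to the present $f$, on $\mathbb T^n_{s/2}$. Almost surely, the non-torus measure over $D_\rho$ is therefore $O(\varepsilon)$, uniformly for $\rho\le\varepsilon^{-\sigma}$.

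For the complement we use [BC2, Theorem 1.1]. After normalizing $f$, its hypotheses are:

- $\liminf|f_k|e^{|k|s}|k|^n>0$ as $|k|\to\infty$ through primitive vectors;
- for each primitive $k$, the function $\sum_jf_{jk}e^{ij\theta}$ is Morse with distinct critical values.

The first holds almost surely by Borel–Cantelli, since $\mathbb P(|f_k|e^{|k|s}<|k|^{-n})\le C|k|^{1-2n}$. The second holds almost surely because, given the other coefficients, it fails only for a null set of values of $f_k$ [BC3, §1.2].

With cutoff $|\log\varepsilon|^2$, that theorem bounds the non-torus measure outside a set $\mathcal R^2\times\mathbb T^n$ by $e^{-c|\log\varepsilon|^2}$. By the construction of $\mathcal R^2$ [BC3, §2], each of its points satisfies $|y\cdot k|,|y\cdot l|\le\sqrt\varepsilon\,|\log\varepsilon|^C$ for two independent vectors of length at most $|\log\varepsilon|^2$. Hence $\mathcal R^2\subset D_\rho$ for some dyadic $\rho\le\varepsilon^{-\sigma}$, and the theorem follows. ∎
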